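\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,float}
\usepackage[noend]{algorithmic}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Proof}{\smallskip\noindent\textit{\textbf{Proof}}\quad}
\newcommand{\Proofof}[1]{\smallskip\noindent\textit{\textbf{Proof of #1:}}\quad}
\newcommand{\QED}{\hfill\ensuremath{\blacksquare}\medskip}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbf{E}}
\floatstyle{ruled}
\newfloat{algo}{tbp}{lop}
\floatname{algo}{Algorithm}

\title{Weighted $(2k-1)$-Spanners of Size $O(n^{1+1/k})$ in Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
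We give a randomized parallel algorithm that matches the stretch and size bounds
of the greedy spanner on weighted graphs. With constants independent of $k$, it gives:
\begin{itemize}
\item A spanner with stretch $2k-1$ and $O(n^{1+1/k})$ edges in $O(m)$ expected
work, for every integer $k\ge1$ and arbitrary positive weights.
\item Expected depth $O(\log^2n+\log U)$, where $U$ is the aspect ratio of the weights.
\end{itemize}
Earlier near-linear time algorithms, sequential ones included, lose either a
factor of $k$ in the size or a factor of at least $1+\epsilon$ in the stretch.
The best previous running time with neither loss was $O(kn^{2+1/k})$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Randomized clustering is the standard way to build spanners quickly.
On unweighted graphs it loses nothing: one exponential start time clustering
gives stretch $2k-1$ with $O(n^{1+1/k})$ edges in linear work~\cite{EN19,FGV21}.
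These are the bounds of the greedy algorithm~\cite{ADDJS93}, and under the
girth conjecture of Erd\H{o}s the exponent cannot be improved.

The greedy algorithm has the same guarantees on weighted graphs, but the fast
algorithms do not.
One family of them rounds the weights and treats each weight class as unweighted.
In this way Miller, Peng, Vladu and Xu~\cite[Theorem 1.1]{MPVX15} obtained stretch
$O(k)$ and size $O(n^{1+1/k}\log k)$ in linear work.
The best sequential result in this family, by Le and Solomon~\cite{LS22}, has
stretch $(2k-1)(1+\epsilon)$ and size $O(n^{1+1/k}\epsilon^{-1}\log\epsilon^{-1})$.
The algorithm of Baswana and Sen~\cite{BS07} does not round, and has stretch $2k-1$.
However, each vertex may pay for $n^{1/k}$ edges on each of $k$ levels, which
leads to size $O(kn^{1+1/k})$ and work $O(km)$.

In this paper we remove both losses.

\begin{theorem}
\label{thm:main}
There is a randomized algorithm that, given an undirected graph $G$ with positive
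edge weights and an integer $k\ge1$, always returns a $(2k-1)$-spanner of $G$
with $O(n^{1+1/k})$ edges.
It takes $O(m)$ expected work and $O(\log^2n+\log U)$ expected depth, where $U$
is the largest edge weight divided by the smallest.
All the hidden constants are absolute.
\end{theorem}

In particular, the sequential running time is linear whatever the weights are.
The case $k=\lfloor\log n\rfloor$ gives stretch $O(\log n)$ with $O(n)$ edges.

We use the fact that an edge handled on an early level of a clustering
hierarchy gets a detour with fewer than $2k-1$ hops.
Such a detour may contain edges slightly heavier than the one it replaces.
When all weights are within a factor of $1+1/k$, we show that this freedom lets
each vertex pay on just two levels: the last one, and one of its own choosing.

It remains to bring the weights this close together without paying for each weight class.
For this we compare the weight of an edge with the distance from its endpoints
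to a random sample of the vertices.
If the edge is light in this comparison, it lies in a region with small balls,
where detours of half the allowed length are cheap.
If it is heavy, it has hops to spare, and we trade them for a sparser clustering.
The cost then decays geometrically over the weight classes.

Section~\ref{sec:related} introduces our tools and discusses earlier work.
Section~\ref{sec:near} treats nearly equal weights, Section~\ref{sec:bounded}
treats weights within a factor of two, and Section~\ref{sec:weighted} proves
Theorem~\ref{thm:main}.
Three subroutines that adapt known techniques are analyzed in the appendices.

Two questions remain.
Our algorithm is randomized, whereas that of~\cite{LS22} is deterministic.
Also, our depth exceeds the $O(k\log^*n)$ of~\cite{BS07}, and it exceeds the
$O(k\log^*n\log U)$ of~\cite{MPVX15} when $k\log U$ is small.
We do not know whether depth $O(k\log^*n)$ is compatible with the other bounds
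in Theorem~\ref{thm:main}.

\section{Background and Related Works}
\label{sec:related}

The input $G=(V,E,w)$ is a simple graph with $n$ vertices and $m$ edges, and has
no isolated vertices. Logarithms are base two.
An edge set $H$ \emph{covers} the edge $e=uv$ if $\dist_H(u,v)\le(2k-1)w(e)$.
A subgraph is a $(2k-1)$-spanner exactly when it covers every edge.

If $k>\log n$ we replace $k$ by $\lfloor\log n\rfloor$, as the size bound is
$O(n)$ either way.
For $k\le40$ we use the algorithm of~\cite{BS07}, whose bounds are listed in
Figure~\ref{fig:list}. So throughout the paper
\[
40<k\le\log n,\qquad q=n^{1/k}\ge2,\qquad
\delta=\max\Bigl\{\frac1k,\frac1{\log q}\Bigr\}\le1 .
\]

We often partition a set of edges into classes and \emph{split} the graph
accordingly: each class receives private copies of the endpoints of its edges,
and we take the disjoint union of the classes.
The weights in each class may then be multiplied by a common factor.
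An edge covered in the split graph is also covered in the original one.
Splitting can increase the number of vertices, but every connected component
still has at most $n=q^k$ of them. We call graphs with this property \emph{admissible}.
Every auxiliary graph will have at most $m$ edges and $2m$ vertices.

We work in the CRCW PRAM model, with unit cost arithmetic, floors and logarithms.
A \emph{round} consists of a constant number of operations of the following
kinds: grouping items by a key, prefix sums, and taking the sum or minimum in
each group.
A round takes linear expected work in the number of items involved, and
$O(\log n)$ expected depth; see~\cite{GSSB15} for grouping.

\subsection{Exponential Start Time Clustering}

We need a version of the clustering of~\cite{MPX13,MPVX15} in which vertices
carry labels, and vertices with the same label share a start time.
Its cost depends on the number of labels near a vertex, and not on the size of the graph.
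The rule for keeping edges follows Elkin and Neiman~\cite{EN19}, and the capped
start times follow Forster, Gr\"osbacher and de Vos~\cite{FGV21}.
The proof is in Appendix~\ref{sec:proofs}.

\begin{lemma}
\label{lem:est}
Let $\Gamma$ be an unweighted multigraph with a label on each vertex, let
$h\ge1$ be an integer, and let $Q>1$.
Let $N(v)$ be the number of distinct labels within $h$ hops of $v$.
In linear expected work and $O(h)$ rounds we can find an edge set $F$ with
\[
\E|F|\le\sum_v\Bigl(1+Q+\frac{N(v)}{Q^{h-1}}\Bigr)
\]
such that for every edge $uv$ there are vertices $x,y$ with the same label
and $\dist_F(u,x)+\dist_F(y,v)\le2h-1$.
\end{lemma}

Giving each vertex its own label recovers the known result for unweighted graphs.

\begin{corollary}[\cite{EN19,FGV21}]
\label{cor:unweighted}
If each component of $\Gamma$ has at most $Q^h$ vertices, then within the same
bounds we can find a $(2h-1)$-spanner of $\Gamma$ with $O(Q)$ expected edges per vertex.
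\end{corollary}

\subsection{Choosing Representative Sets}

A maximal disjoint subfamily of a family of $b$-element sets meets every member
of the family. We need a subfamily with this property, but cannot afford to
read all of the sets.
The next lemma, proved in Appendix~\ref{sec:proofs}, combines the nearly
independent sets of Blelloch, Peng and Tangwongsan~\cite{BPT11} with a
sampling step in the spirit of~\cite{KKT95}.

\begin{lemma}
\label{lem:sets}
Suppose we have random access to $M$ sets of size $b$, whose union has $R$ elements.
We can select at most $32R/b$ of them so that each of the $M$ sets intersects a
selected one. In expectation this takes $O(M+b^2R)$ work and $O(b+\log M)$ rounds.
\end{lemma}

\subsection{Spanners}

Spanners were introduced by Peleg and Sch\"affer~\cite{PS89}.
Figure~\ref{fig:list} lists the constructions for weighted graphs that are
closest to ours.

\begin{figure}[ht]
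\centering\small
\begin{tabular}{ccccc}
Stretch & Size & Work & Depth & Notes\\ \hline
$2k-1$ & $O(n^{1+1/k})$ & $O(m(n^{1+1/k}+n\log n))$ & -- & \cite{ADDJS93}\\
$2k-1$ & $O(n^{1+1/k})$ & $O(kn^{2+1/k})$ & -- & \cite{RZ11}\\
$2k-1$ & $O(kn^{1+1/k})$ & $O(km)$ & $O(k\log^*n)$ & \cite{BS07}\\
$O(k)$ & $O(n^{1+1/k}\log k)$ & $O(m)$ & $O(k\log^*n\log U)$ & \cite{MPVX15}\\
$(2k-1)(1+\epsilon)$ & $O_\epsilon(n^{1+1/k}\log k)$ & $O(m)$ & -- & \cite{EN19}\\
$(2k-1)(1+\epsilon)$ & $O_\epsilon(n^{1+1/k})$ & $O_\epsilon(m)$ & -- & \cite{LS22}\\
$O(4^{\log^*n}\log n)$ & $O(n)$ & $m\poly\log n$ & $\poly\log n$ & \cite{BEG22}\\
$2k-1$ & $O(n^{1+1/k})$ & $O(m)$ & $O(\log^2n+\log U)$ & new
\end{tabular}
\caption{Spanner algorithms for weighted graphs. A dash means that we quote the
sequential bound only.}
\label{fig:list}
\end{figure}

The factor hidden in the bounds of~\cite{LS22} is $\epsilon^{-1}\log\epsilon^{-1}$.
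It becomes $k\log k$ if $\epsilon$ is chosen to make the stretch $2k$.
To our knowledge, no subquadratic algorithm was known with stretch $2k-1$ and
size $O(n^{1+1/k})$ for all $k$.
The paper~\cite{MPVX15} also constructs hopsets for approximate shortest paths.
That application has since been improved to polylogarithmic depth~\cite{Li20},
and we do not pursue it here.

Several of our ingredients have appeared before.
The hierarchy in Section~\ref{sec:near} is a variant of the one in~\cite{BS07}.
Parter~\cite{Par22} placed each vertex in many clusters of such a hierarchy in
order to tolerate faults; we do so to obtain concentration.
The better stretch of the early levels has been used for
$(\alpha,\beta)$-spanners~\cite{BP20}.
The bound on balls that avoid a random sample, used in Section~\ref{sec:bounded},
is the one behind the distance oracles of Thorup and Zwick~\cite{TZ05}.
Section~\ref{sec:weighted} contracts light clusters as in~\cite{MPVX15}, and
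Appendix~\ref{sec:coarse} clusters along a minimum spanning tree as in~\cite{LS22}.

\section{Spanners in Nearly Unweighted Graphs}
\label{sec:near}

We begin with a clustering hierarchy, described in terms of tokens that travel
through the graph. It is helpful to think of $w(e)$ as the time at which the edge $e$ opens.
On each level most tokens are destroyed, and each vertex collects the first
$\lambda$ survivors that its neighbors can pass to it.
The routine is given in Algorithm~\ref{alg:relay}, and works for arbitrary positive weights.

\begin{algo}[ht]
\textsc{Relay}$(G',\lambda,Q,L)$

\underline{Input:} A weighted graph $G'$, integers $\lambda,L\ge1$, and $Q\ge2$.

\underline{Output:} Token lists $S_\ell(v)$ and times $\tau_\ell(v)$ for $0\le\ell\le L$, and an edge set $F$.

\begin{algorithmic}[1]
\STATE For each $v$, let $S_0(v)$ consist of $\lambda$ new tokens with \emph{origin} $v$, and let $\tau_0(v)=0$.
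\FOR{$\ell=1$ to $L$}
\STATE Let each remaining token survive independently with probability $1/Q$.
\STATE Define the \emph{arrival time} of a token $x$ at $v$ as the minimum of
$\max\{w(uv),\tau_{\ell-1}(u)\}$ over the neighbors $u$ of $v$ with $x\in S_{\ell-1}(u)$.
If there is no such $u$, then $x$ does not arrive.
\STATE If at least $\lambda$ survivors arrive at $v$, let $S_\ell(v)$ be the first
$\lambda$ of them, with ties broken by name, and let $\tau_\ell(v)$ be the last of
their arrival times. For each of them, add to $F$ an edge attaining its arrival time.
\STATE For all other $v$, let $S_\ell(v)=\emptyset$ and $\tau_\ell(v)=\infty$.
\ENDFOR
\end{algorithmic}
\caption{A hierarchy in which a vertex joins $\lambda$ clusters per level.}
\label{alg:relay}
\end{algo}

The times $\tau_\ell(v)$ need not be monotone in $\ell$.
Let $X_\ell(v)$ be the set of tokens, surviving or not, that arrive at $v$ on
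level $\ell$ strictly before time $\tau_\ell(v)$.
These sets are used only in the analysis.

\begin{lemma}
\label{lem:relay}
On a graph with $n'$ vertices and $m'$ edges, \textsc{Relay} takes $O(L\lambda)$
rounds and $O(L\lambda n'+L\lambda^2m'/Q)$ expected work, and $|F|\le L\lambda n'$.
Furthermore:
\begin{enumerate}
\item If $x\in S_\ell(v)$, then $F$ has a path from $v$ to the origin of $x$ with
at most $\ell$ edges, each of weight at most $\tau_\ell(v)$.
\item $\Pr[|X_\ell(v)|>t]\le e^{-t/(8Q)}$ for each integer $t\ge2\lambda Q$.
In particular, $\E|X_\ell(v)|=O(\lambda Q)$.
\end{enumerate}
\end{lemma}

\Proof
Only survivors need to be sent along edges, so a level sends at most
$2m'\lambda/Q$ messages in expectation.
We keep the earliest message for each vertex and token, and then extract
$\lambda$ minima at each vertex. This gives the work and the number of rounds.
The bound on $|F|$ is immediate.

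If $x\in S_\ell(v)$ arrived from $u$, then $x\in S_{\ell-1}(u)$, and both $w(uv)$ and
$\tau_{\ell-1}(u)$ are at most $\tau_\ell(v)$. Part 1 follows by induction.

For Part 2, condition on the earlier levels. This fixes the order in which
tokens arrive at $v$. If $|X_\ell(v)|>t$, then fewer than $\lambda$ of the first $t$ survive.
The number of survivors among them is binomial with mean $t/Q\ge2\lambda$, so the
Chernoff bound applies.
\QED

The algorithm of~\cite{BS07} corresponds to connecting $v$ to the tokens of
$X_\ell(v)$ on every level. We instead let $v$ pay on the level where it waits
the longest. With $L=k-1$, define
\[
T(v)=\max_{1\le\ell\le k-1}\tau_\ell(v),\qquad
\ell(v)=\min\{\ell\ge1:\tau_\ell(v)=T(v)\}.
\]
An edge $uv$ is a \emph{top} edge if $w(uv)\ge\min\{\tau_{k-1}(u),\tau_{k-1}(v)\}$,
and a \emph{low} edge otherwise.
The \emph{owner} of a low edge is the endpoint with the larger $T(\cdot)$.
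A tie goes to the endpoint with the smaller $\ell(\cdot)$, and any further tie is
broken arbitrarily.
The following lemma shows that one level accounts for all the edges a vertex owns.

\begin{lemma}
\label{lem:owner}
If $v$ owns the low edge $uv$, then $S_{\ell(v)-1}(u)$ has $\lambda$ tokens and
is contained in $X_{\ell(v)}(v)$.
\end{lemma}

\Proof
Let $\ell=\ell(v)$. We first check that $\tau_{\ell-1}(u)<T(v)$.
This is clear if $\ell=1$ or if $T(u)<T(v)$.
Otherwise $T(u)=T(v)$ and $1\le\ell-1<\ell(u)$, and it follows from the
minimality of $\ell(u)$.
In particular $\tau_{\ell-1}(u)$ is finite, so the list has $\lambda$ tokens.
As the edge is low, we also have $w(uv)<\tau_{k-1}(v)\le T(v)$.
Hence every token in the list arrives at $v$ strictly before $T(v)=\tau_\ell(v)$.
\QED

The level $\ell(v)$ depends on the random choices, and tends to be one on which
$v$ was unlucky. With $\lambda=1$ this could cost a factor of $\log k$, as it does in
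Pettie's analysis of the unweighted Baswana--Sen algorithm~\cite{Pet10}.
We therefore take $\lambda=k$. Then even the largest of the sets $X_\ell(v)$ has
expected size $O(kq)$, while a single edge connects $v$ to $k$ tokens.
Algorithm~\ref{alg:near} also shortens the lists on sparse graphs, in order to
keep the work linear.

\begin{algo}[ht]
\textsc{NearlyUnweightedSpanner}$(G')$

\underline{Input:} An admissible graph with $n'$ vertices, $m'$ edges and weights
in $[1,1+1/k]$, where $q\ge2^k$.

\underline{Output:} A $(2k-1)$-spanner $H$ of $G'$.

\begin{algorithmic}[1]
\STATE Let $\rho=m'/(qn')$. If $\rho\le1$, return all the edges.
\STATE Run \textsc{Relay}$(G',k,2q,k-1)$ and let $H=F$.
\STATE Write each top edge as $uv$ with $\tau_{k-1}(u)\le w(uv)$, and give it the key
$(v,x)$, where $x$ is the first token of $S_{k-1}(u)$.
Add the lightest edge with each key to $H$. \label{ln:top}
\STATE Let $b=\lceil\rho^{1/3}\rceil$. If $2b<k$, mark each token independently with
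probability $2b/k$. Otherwise reset $b=k$ and mark all tokens.
\STATE For each low edge $e=uv$ with owner $v$: if $S_{\ell(v)-1}(u)$ has fewer than
$b$ marked tokens, add $e$ to $H$. Otherwise let $P_e$ consist of the pairs $(v,x)$,
where $x$ ranges over the first $b$ of them. \label{ln:mark}
\STATE Apply Lemma~\ref{lem:sets} to the sets $P_e$, and add to $H$ the edges whose
sets are selected. \label{ln:select}
\end{algorithmic}
\caption{Spanner construction for nearly equal weights.}
\label{alg:near}
\end{algo}

\begin{lemma}
\label{lem:near}
Given an admissible graph with $n'$ vertices, $m'$ edges and weights in $[1,1+\delta]$,
we can find a $(2k-1)$-spanner of expected size $O(qn')$.
In expectation this takes $O(m'+n')$ work and $O(\log n)$ rounds.
\end{lemma}

\Proof
Suppose first that $\log q<k$, so that $\delta=1/\log q$. Here we can ignore the weights.
Let $h=\lfloor k/(1+\delta)\rfloor\ge k/4$. Then
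\[
k/h\le(1+\delta)(1+1/h)\le(1+\delta)(1+4\delta)\le1+9\delta ,
\]
so $n^{1/h}\le q^{1+9\delta}=512q$.
Corollary~\ref{cor:unweighted} with $Q=512q$ gives $O(qn')$ expected edges and
stretch $(2h-1)(1+\delta)\le2k-1$.

Otherwise $q\ge2^k$ and $\delta=1/k$, and we run Algorithm~\ref{alg:near}.
We may assume $\rho>1$.

We first bound the stretch. Let $e=uv$ be a top edge with key $(v,x)$, and let
$u'v$ be the edge kept for this key.
Then $\tau_{k-1}(u)\le w(e)$ and $\tau_{k-1}(u')\le w(u'v)\le w(e)$.
By Lemma~\ref{lem:relay}, the walk from $v$ to $u'$, to the origin of $x$, and on to $u$
has at most $2k-1$ edges, none heavier than $e$.
Now let $e=uv\notin H$ be a low edge owned by $v$.
Then $P_e$ shares a pair $(v,x)$ with the set of a selected edge $u'v$.
The token $x$ lies in both $S_{\ell(v)-1}(u)$ and $S_{\ell(v)-1}(u')$, so the same
kind of walk has at most $2\ell(v)-1\le2k-3$ edges.
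Its weight is at most $(2k-3)(1+1/k)<2k-1\le(2k-1)w(e)$.

Next we bound the size. We have $|F|\le k^2n'=O(qn')$.
The expected number of tokens in a component that survive $k-1$ levels is at most
$kq^k/(2q)^{k-1}\le q$, so Line~\ref{ln:top} adds at most $qn'$ edges in expectation.
Line~\ref{ln:mark} adds nothing if all tokens are marked, by Lemma~\ref{lem:owner}.
Otherwise the number of marked tokens in a full list is binomial with mean $2b$,
and the expected number of edges added is at most
\[
m'e^{-b/4}\le qn'\cdot\rho\,e^{-\rho^{1/3}/4}=O(qn').
\]
For Line~\ref{ln:select}, Lemma~\ref{lem:relay} and a union bound over the levels give
\[
\E\max_\ell|X_\ell(v)|\le\lceil4kq\rceil+k\sum_{t\ge4kq}e^{-t/(16q)}=O(kq).
\]
By Lemma~\ref{lem:owner}, each element of a set $P_e$ is a pair $(v,x)$ in which $x$
is a marked token of $X_{\ell(v)}(v)$.
Tokens are marked independently of \textsc{Relay}, with probability at most $2b/k$.
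So the size $R$ of the union satisfies $\E R=O(bqn')$, and Lemma~\ref{lem:sets}
selects $O(qn')$ edges in expectation.

Finally, \textsc{Relay} takes $O(k^2n'+k^3m'/q)=O(m')$ expected work, since $q\ge2^k$
and $m'>qn'$.
We extract the marked tokens from all lists once, in $O(k^2n')$ work.
After that each $P_e$ is represented by $v$ and a pointer.
As $b\le4\rho^{1/3}$, Line~\ref{ln:select} takes $O(m'+b^3qn')=O(m')$ expected work.
The expected number of rounds is $O(k^2+\log n)$, and $k^2\le k\log q=\log n$.
\QED

\section{Spanners in Graphs with Bounded Weights}
\label{sec:bounded}

We now allow weights in $[1,2]$. Applying Lemma~\ref{lem:near} to each of the
$1/\delta$ weight classes would be too expensive, so we arrange for each vertex
to take part in only a constant number of such applications.

Let $i=\lfloor k/2\rfloor$, and put each vertex in a set $A$ independently with
probability $q^{-i}$. Let $D(v)=\dist(v,A)$, which may be infinite.
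For an edge $e=uv$ define the integer
\[
z(e)=\min\bigl\{2i,\ \lceil\min\{D(u),D(v)\}\rceil-1\bigr\}\ge-1 .
\]
We call $e$ \emph{light} if $w(e)\le z(e)/i$. This includes all edges with $z(e)=2i$.
For any other edge let
\[
j(e)=\Bigl\lfloor\frac{w(e)-z(e)/i}{\delta}\Bigr\rfloor ,
\qquad\text{so that } 0\le j(e)\le3/\delta .
\]
Such an edge is \emph{critical} if $j(e)<42$, and \emph{heavy} otherwise.
Since $D$ changes by at most $2$ along an edge, every vertex $v$ has the following properties:
\begin{enumerate}
\item[(a)] The edges at $v$ have at most three different values of $z$.
\item[(b)] Each edge $e$ at $v$ has $z(e)<D(v)$. If $e$ is not light, then also $D(v)\le z(e)+3$.
\end{enumerate}

A heavy edge is so close to $A$, relative to its weight, that its detour can
afford on the order of $jk\delta$ extra hops. For $42\le j\le3/\delta$ we set
\[
g_j=\lceil jk\delta/12\rceil,\qquad h_j=k-i+g_j,\qquad Q_j=q^{(k-i)/h_j}.
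\]
Here $g_j\le k$, so $h_j\le2k$ and $g_j/h_j\ge j\delta/24$.
As $\delta\log q\ge1$, this gives
\begin{equation}
\label{eq:decay}
1<Q_j=q^{1-g_j/h_j}\le q\cdot2^{-j/24}.
\end{equation}

\begin{algo}[ht]
\textsc{BoundedWeightSpanner}$(G')$

\underline{Input:} An admissible graph with weights in $[1,2]$.

\underline{Output:} A $(2k-1)$-spanner of $G'$.

\begin{algorithmic}[1]
\STATE Sample $A$ and grow a shortest path forest from it, up to distance $2i+2$.
Let $a(v)$ be the root of the tree containing $v$.
\STATE Split the light edges by $z$. Apply Lemma~\ref{lem:est} with $h=i$, $Q=q$, and
all labels distinct.
\STATE Split the critical edges by $(z,j)$. Rescale each class to have minimum weight $1$,
and apply Lemma~\ref{lem:near} to the split graph.
\STATE Split the heavy edges by $(z,j)$. Apply Lemma~\ref{lem:est} to each class, with
$h=h_j$, $Q=Q_j$, and labels $a(v)$.
\STATE Return the forest together with all the edges found.
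\end{algorithmic}
\caption{Spanner construction for weights within a factor of two.}
\label{alg:bounded}
\end{algo}

\begin{lemma}
\label{lem:bounded}
Given an admissible graph with $n'$ vertices, $m'$ edges and weights in $[1,2]$,
Algorithm~\ref{alg:bounded} finds a $(2k-1)$-spanner of expected size $O(qn')$.
In expectation it takes $O(m'+n')$ work and $O(\log n)$ rounds.
\end{lemma}

\Proof
The forest has fewer than $n'$ edges. We consider the three kinds of edges in turn.

A light edge gets a path with at most $2i-1$ edges, whose weight is at most $4i-2\le2k-2$.
For the size, consider the copy of $v$ in the class $z$.
The edges in this class weigh at most $z/i$, so by (b), every vertex within $i$
hops of this copy belongs to
\[
B(v)=\{y:\dist(v,y)<D(v)\}.
\]
If we list the component of $v$ by distance from $v$, then all of $B(v)$ comes before
any member of $A$. Hence $\E|B(v)|\le q^i$.
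By (a) and Lemma~\ref{lem:est}, the copies of $v$ contribute at most
$3(1+q+\E|B(v)|/q^{i-1})=O(q)$ edges in expectation.

The weights in a critical class are at least $1$ and lie in an interval of length
$\delta$, so after rescaling they lie in $[1,1+\delta]$.
By (a), each vertex has at most $3\cdot42$ copies.
Lemma~\ref{lem:near} therefore covers the critical edges with $O(qn')$ expected edges.

Now let $e=uv$ be a heavy edge in the class $(z,j)$, and write $w=w(e)$.
All edges in this class weigh at most $w+\delta$, and $z\le i(w-j\delta)$.
The vertices $x,y$ given by Lemma~\ref{lem:est} have the same root.
Both are endpoints of edges in the class, so by (b) the forest joins them by a
path of weight at most $2(z+3)$. The distance from $u$ to $v$ in the output is thus at most
\begin{align*}
2(z+3)+(2h_j-1)(w+\delta)
&\le(2k-1)w+2g_jw+6+2h_j\delta-2ij\delta\\
&\le(2k-1)w+\Bigl(\frac{jk\delta}3+4\Bigr)+6+4k\delta-\frac{2jk\delta}3\\
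&\le(2k-1)w+k\delta\Bigl(14-\frac j3\Bigr)\ \le\ (2k-1)w .
\end{align*}
Here we used $w\le2$, $h_j\le2k$, $i\ge k/3$, $k\delta\ge1$ and $j\ge42$.
For the size, let $N^*(v)$ be the number of vertices of $A$ in the component of $v$.
It bounds $N(v)$ in every heavy class, and $\E N^*(v)\le q^{k-i}=Q_j^{h_j}$.
By (a), $v$ has at most three copies for each $j$. By~\eqref{eq:decay}, their
expected total contribution is at most
\[
\sum_j3\Bigl(1+Q_j+\frac{\E N^*(v)}{Q_j^{h_j-1}}\Bigr)\le9\sum_jQ_j=O(q).
\]

It remains to bound the cost. As all weights are at least $1$, the search from $A$
can settle all vertices with distance in $[t,t+1)$ in its $t$th step.
It takes $O(k)$ rounds and scans each edge at most twice.
The distances it finds determine all the values $z(e)$, and it reaches both
endpoints of every heavy edge.
Each edge belongs to one class, and all classes are processed together, so the
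bounds follow from Lemmas~\ref{lem:est} and~\ref{lem:near}.
\QED

\section{Spanners in Weighted Graphs}
\label{sec:weighted}

To handle arbitrary weights, we run a constant number of levels of \textsc{Relay}.
This gives each vertex a threshold, and covers the edges below it.
Edges within a constant factor of the thresholds of both endpoints go to
Lemma~\ref{lem:bounded}.
For the remaining edges we can contract the clusters. This loses a constant factor in
stretch, but leaves so few vertices that the following coarse bound is enough.
It is proved in Appendix~\ref{sec:coarse}.

\begin{lemma}
\label{lem:coarse}
Let $h\ge1$ be an integer and let $Q\ge2$. Given a weighted multigraph with
$n'\le Q^h$ vertices, $m'$ edges and aspect ratio at most $U$, we can find a
$6h$-spanner of expected size $O(Qn')$.
In expectation this takes $O(m'+n')$ work and $O(h\log n+\log U)$ depth.
\end{lemma}

\Proofof{Theorem~\ref{thm:main}}
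Run \textsc{Relay}$(G,1,q,40)$ and start with $H=F$, which has $O(n)$ edges.
Let $\theta(v)=\tau_{40}(v)$. We call an edge $e=uv$
\begin{itemize}
\item \emph{early}, if $w(e)<\max\{\tau_\ell(u),\tau_\ell(v)\}$ for some $1\le\ell\le40$;
\item \emph{pinned}, if it is not early and $w(e)\le40\min\{\theta(u),\theta(v)\}$;
\item \emph{late}, otherwise.
\end{itemize}

Early edges are treated as in~\cite{BS07}. Take the least $\ell$ in the definition,
and name the endpoints so that $w(e)<\tau_\ell(v)$.
By minimality $\tau_{\ell-1}(u)\le w(e)$, so $S_{\ell-1}(u)$ consists of one token
$x$, and $x\in X_\ell(v)$.
We give $e$ the key $(v,\ell,x)$ and add the lightest edge with each key to $H$.
If $u'v$ is the edge kept for the key of $e$, then $\tau_{\ell-1}(u')\le w(u'v)\le w(e)$.
So the walk through $u'$ and the origin of $x$ has at most $2\ell-1\le2k-1$ edges,
none heavier than $e$.
The expected number of keys is at most $\sum_{v,\ell}\E|X_\ell(v)|=O(qn)$.

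The pinned edges at $v$ have weights in $[\theta(v),40\theta(v)]$.
So when we split the pinned edges by $\lfloor\log w(e)\rfloor$, each vertex gets at
most seven copies. We rescale each class into $[1,2]$ and apply
Lemma~\ref{lem:bounded}. This covers the pinned edges with $O(qn)$ expected edges.

For the late edges, let $\eta(v)$ be the minimum of $w(uv)+40\theta(u)$ over $u$ equal
or adjacent to $v$, where $w(vv)=0$.
If $\eta(v)$ is finite, fix a minimizer $u$, add $uv$ to $H$ unless $u=v$, and let
$c(v)$ be the origin of the token in $S_{40}(u)$.
This adds at most $n$ edges, and $\dist_H(v,c(v))\le\eta(v)$ by Lemma~\ref{lem:relay}.
A late edge $e$ has an endpoint with $40\theta<w(e)$. Hence both of its endpoints satisfy
\begin{equation}
\label{eq:center}
\dist_H(v,c(v))\le2w(e).
\end{equation}
Form a multigraph $G'$ on the origins of the tokens that survived all $40$ levels.
For each late edge $e=uv$ with $c(u)\ne c(v)$, it has an edge $c(u)c(v)$ of weight $w(e)$.
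The expected number of vertices of $G'$ is at most $n/q^{40}$.
Apply Lemma~\ref{lem:coarse} with $Q=q^{40}$ and $h=\lfloor k/20\rfloor$.
This is allowed since $h\ge k/40$, and so $Q^h\ge n$.
We add the late edges corresponding to its output to $H$; there are $O(n)$ of them in expectation.
By~\eqref{eq:center}, an edge of weight $w$ in the spanner of $G'$ yields a walk of weight
at most $5w$ in $H$ between its endpoints. So every late edge $e=uv$ has
\[
\dist_H(u,v)\le4w(e)+5\cdot6h\cdot w(e)\le(3k/2+4)\,w(e)\le(2k-1)w(e).
\]

Thus $H$ is always a $(2k-1)$-spanner, and $\E|H|=O(qn)=O(n^{1+1/k})$.
Apart from Lemma~\ref{lem:coarse}, we used $O(m)$ work and $O(\log n)$ rounds in expectation.
The total is $O(m)$ expected work and $O(\log^2n+\log U)$ expected depth.
Finally, we repeat the algorithm until $|H|$ is at most twice our bound on its expectation.
By Markov's inequality this takes at most two trials on average.
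The same repetition applies when $k\le40$.
\QED

The term $\log U$ comes from one stable sort in Appendix~\ref{sec:coarse}, on keys
from a range of size $O(1+\log U)$.
If this range has size $\poly\log n$, a constant number of radix sort passes in base
$\lceil\log n\rceil$ suffice. In general we may use a parallel comparison sort.

\begin{corollary}
The spanner of Theorem~\ref{thm:main} can be found in $O(\log^2n)$ expected depth,
with $O(m)$ expected work if $U\le2^{\poly\log n}$, and with $O(m\log n)$ expected
work for arbitrary $U$.
\end{corollary}

\begin{thebibliography}{MPVX15}
\small

\bibitem[ADD+93]{ADDJS93}
I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares.
On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 1993.

\bibitem[BEG+22]{BEG22}
M.~Bezdrighin, M.~Elkin, M.~Ghaffari, C.~Grunau, B.~Haeupler, S.~Ilchi, and V.~Rozho\v{n}.
Deterministic distributed sparse and ultra-sparse spanners and connectivity certificates.
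\emph{SPAA}, 2022. arXiv:2204.14086.

\bibitem[BP20]{BP20}
U.~Ben-Levy and M.~Parter. New $(\alpha,\beta)$ spanners and hopsets. \emph{SODA}, 2020.

\bibitem[BPT11]{BPT11}
G.~Blelloch, R.~Peng, and K.~Tangwongsan.
Linear-work greedy parallel approximate set cover and variants. \emph{SPAA}, 2011.

\bibitem[BS07]{BS07}
S.~Baswana and S.~Sen. A simple and linear time randomized algorithm for computing
sparse spanners in weighted graphs. \emph{Random Struct. Algorithms}, 2007.

\bibitem[CKT96]{CKT96}
R.~Cole, P.~Klein, and R.~Tarjan. Finding minimum spanning forests in logarithmic
time and linear work using random sampling. \emph{SPAA}, 1996.

\bibitem[EN19]{EN19}
M.~Elkin and O.~Neiman. Efficient algorithms for constructing very sparse spanners
and emulators. \emph{ACM Trans. Algorithms}, 2019. arXiv:1607.08337.

\bibitem[FGV21]{FGV21}
S.~Forster, M.~Gr\"osbacher, and T.~de Vos. An improved random shift algorithm for
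spanners and low diameter decompositions. \emph{OPODIS}, 2021. arXiv:2111.08975.

\bibitem[GSSB15]{GSSB15}
Y.~Gu, J.~Shun, Y.~Sun, and G.~Blelloch. A top-down parallel semisort. \emph{SPAA}, 2015.

\bibitem[KKT95]{KKT95}
D.~Karger, P.~Klein, and R.~Tarjan. A randomized linear-time algorithm to find
minimum spanning trees. \emph{J. ACM}, 1995.

\bibitem[Li20]{Li20}
J.~Li. Faster parallel algorithm for approximate shortest path. \emph{STOC}, 2020.

\bibitem[LS22]{LS22}
H.~Le and S.~Solomon. Near-optimal spanners for general graphs in (nearly) linear
time. \emph{SODA}, 2022. arXiv:2108.00102.

\bibitem[MPVX15]{MPVX15}
G.~Miller, R.~Peng, A.~Vladu, and S.~C.~Xu. Improved parallel algorithms for spanners
and hopsets. \emph{SPAA}, 2015. arXiv:1309.3545.

\bibitem[MPX13]{MPX13}
G.~Miller, R.~Peng, and S.~C.~Xu. Parallel graph decompositions using random shifts.
\emph{SPAA}, 2013.

\bibitem[Par22]{Par22}
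M.~Parter. Nearly optimal vertex fault-tolerant spanners in optimal time:
sequential, distributed, and parallel. \emph{STOC}, 2022.

\bibitem[Pet10]{Pet10}
S.~Pettie. Distributed algorithms for ultrasparse spanners and linear size skeletons.
\emph{Distributed Computing}, 2010.

\bibitem[PS89]{PS89}
D.~Peleg and A.~Sch\"affer. Graph spanners. \emph{J. Graph Theory}, 1989.

\bibitem[RZ11]{RZ11}
L.~Roditty and U.~Zwick. On dynamic shortest paths problems. \emph{Algorithmica}, 2011.

\bibitem[SV88]{SV88}
B.~Schieber and U.~Vishkin. On finding lowest common ancestors: simplification and
parallelization. \emph{SIAM J. Comput.}, 1988.

\bibitem[TZ05]{TZ05}
M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM}, 2005.

\end{thebibliography}

\appendix

\section{Deferred Proofs}
\label{sec:proofs}

\Proofof{Lemma~\ref{lem:est}}
Each label $c$ independently draws $r_c\in\{0,\dots,h-1\}$, with
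$\Pr[r_c\ge t]=Q^{-t}$ for $0\le t\le h-1$.
Let $d(v,c)$ be the number of hops from $v$ to the nearest vertex labeled $c$, and let
$\key_v(c)=(r_c-d(v,c),\,c)$, ordered lexicographically.
The \emph{winner} $\pi(v)$ is the label with the largest key at $v$.
Comparing it with the label of $v$ itself shows that $d(v,\pi(v))\le r_{\pi(v)}\le h-1$.

If $d(v,\pi(v))>0$, then the next vertex on a shortest path from $v$ to the label
$\pi(v)$ has the same winner: a label beating $\pi(v)$ there would also beat it at $v$.
We put one such edge in $F$ for each $v$.
So $F$ joins $v$, in at most $h-1$ hops, to a vertex labeled $\pi(v)$.
The same observation shows that the winners can be computed by one breadth first
search in which the vertices labeled $c$ start at time $h-1-r_c$, and each vertex
forwards only its winner. This takes $O(h)$ rounds and linear work.

An edge $uv$ with $\pi(u)=\pi(v)$ already has the required paths.
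Assign every other edge to the endpoint $v$ whose winning key is smaller.
For each $v$ and $c$, add to $F$ one of the edges $uv$ assigned to $v$ with $\pi(u)=c$,
if there is any. All these edges then have paths of total length at most $1+2(h-1)$.

Suppose $v$ adds an edge $uv$ for the label $c$.
Then $d(v,c)\le d(u,c)+1\le h$ and $\key_u(c)>\key_v(\pi(v))$.
So $c$ is a \emph{near miss}: it does not win at $v$, but would if $r_c$ were larger by one.
The expected number of labels with $d(v,c)\le h$ and $r_c=h-1$ is $N(v)/Q^{h-1}$.
To count the other near misses, fix all draws except $r_c$, and let $t\ge0$ be the least
integer value of $r_c$ that would make $c$ win.
Then $c$ is a near miss with $r_c<h-1$ only if $1\le t\le h-1$ and $r_c=t-1$.
This has probability at most $Q^{-(t-1)}=Q\Pr[r_c\ge t]$, which is $Q$ times the
probability that $c$ wins. As there is one winner, these probabilities sum to at most $Q$.
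\QED

\Proofof{Lemma~\ref{lem:sets}}
We first describe a routine \textsc{Cover} that reads all of its input. It is a
version of the algorithm in~\cite{BPT11}.
Let $C$ be the union of the sets selected so far, and call a set \emph{active} if
at least $b/2$ of its elements are outside $C$.
In each iteration the active sets draw independent random ranks, each element
outside $C$ votes for the active set of lowest rank containing it, and all sets with
at least $b/16$ votes are selected. We stop when no set is active.
At that point every set meets $C$.
Each element casts at most one vote for a selected set, so at most $16R/b$ sets are selected.

Let $\deg(x)$ be the number of active sets containing $x$, and let
$\Phi=\sum_{x\notin C}\deg(x)$. An iteration takes $O(\Phi)$ work and $O(1)$ rounds.
For an active set $P$, let $P^-$ and $P^+$ consist of the $\lceil|P\setminus C|/2\rceil$
elements of $P\setminus C$ of lowest and of highest degree respectively.
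If $x\in P^+$ and $y\in P^-$, then at most $2\deg(x)$ active sets contain $x$ or $y$.
So given that $x$ votes for $P$, the element $y$ does so with probability at least $1/2$.
By Markov's inequality, with conditional probability at least $1/3$, at least a quarter
of $P^-$ votes for $P$. In that case $P$ is selected, since $|P^-|\ge b/4$,
and the term $\deg(x)$ leaves $\Phi$.
The element $x$ votes for only one set, and for $P$ with probability $1/\deg(x)$.
Hence the expected decrease of $\Phi$ is at least $\sum_P|P^+|/3\ge\Phi/6$.
On $M'$ sets, \textsc{Cover} therefore takes $O(bM')$ work and $O(1+\log(bM'))$
rounds in expectation.

The full algorithm has three steps.
\begin{enumerate}
\item Sample each set independently with probability $1/b$, and run \textsc{Cover} on the
sample. Let $C$ be the resulting union.
\item Let each of the $M$ sets test up to $b$ independent random elements of itself,
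stopping when it finds one in $C$.
\item Run \textsc{Cover} from scratch on the sets that found none.
\end{enumerate}
At most $32R/b$ sets are selected, and every set intersects one of them.

Step 1 takes $O(M)$ expected work.
Let $Y$ be the number of input sets that are active with respect to $C$. None of them was sampled.
A union bound over the $2^R$ possible values of $C$ gives
$\Pr[Y\ge t]\le2^Re^{-t/b}$, so $\E Y=O(bR)$.
A set that is not active makes at most two tests in expectation, and reaches Step 3
with probability at most $2^{-b}$.
So Step 2 takes $O(b)$ rounds and $O(M+b\,\E Y+bR)$ expected work, and Step 3 takes
$O(b\,\E Y+b2^{-b}M)$ expected work. The total is $O(M+b^2R)$.
\QED

\section{Coarse Spanners from a Minimum Spanning Forest}
\label{sec:coarse}

Here we prove Lemma~\ref{lem:coarse}. At each weight scale we group vertices that are close in
a minimum spanning forest. The groups at one scale do not depend on those at
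another, so all scales can be processed at once.

\Proofof{Lemma~\ref{lem:coarse}}
Compute a minimum spanning forest $T$, root it, number its vertices in preorder,
and preprocess it for constant time distance queries using lowest common ancestors.
This takes linear work and $O(\log n)$ depth in expectation~\cite{CKT96,SV88}.
Put $T$ in the spanner, and discard each edge $uv$ with $\dist_T(u,v)\le w(uv)$.
Let $E_s$ be the set of remaining edges with weight in $[2^s,2^{s+1})$, and let $T_s$ be the
forest formed by the edges of $T$ with weight less than $2^{s+1}$.

For each nonempty $E_s$, list the endpoints of its edges in preorder as $v_1,\dots,v_p$.
Let $\gamma_t=\min\{2^s,\dist_T(v_t,v_{t+1})\}$, and place $v_t$ in the group numbered
$\lfloor2^{-s}\sum_{t'<t}\gamma_{t'}\rfloor$.
The gaps between two members of a group sum to less than $2^s$, so none of these gaps
was truncated. Hence the two are at distance less than $2^s$ in $T$.
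Contract the groups, apply Corollary~\ref{cor:unweighted} to the resulting multigraph with
edge set $E_s$, and add its output to the spanner.
Each $e\in E_s$ then has a walk that uses at most $2h-1$ edges of $E_s$ and crosses at most
$2h$ groups. Its weight is at most $(2h-1)2^{s+1}+2h\cdot2^s\le6h\cdot w(e)$.

For the size it suffices to show that there are $O(n')$ groups over all scales.
Let $a$ be the number of components of $T_s$ that contain some $v_t$.
By the cycle property, the path in $T$ between the endpoints of an edge in $E_s$ lies in $T_s$.
It weighs more than $2^s$, as the edge was not discarded. Hence $a\le w(T_s)/2^s$.

Two components $C\ne C'$ of $T_s$ cannot alternate in preorder.
Indeed, suppose $x<y<x'<y'$ with $x,x'\in C$ and $y,y'\in C'$.
The descendants of a vertex form an interval, so the root of $C$ is an ancestor of $y$.
As it is not in $C'$, it is a proper ancestor of the root of $C'$.
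The same argument with $x'$ gives the reverse relation, a contradiction.
A sequence on $a$ symbols without such an alternation changes symbol at most $2a-2$ times;
this is the Davenport--Schinzel bound of order two.
These changes contribute at most $(2a-2)2^s$ to $\sum_t\gamma_t$.

For every other $t$, the path from $v_t$ to $v_{t+1}$ lies in $T_s$.
These paths are contained in disjoint segments of the Euler tour of $T$, so their
total weight is at most $2w(T_s)$.
The number of groups at scale $s$ is therefore at most
$1+(2a-2)+2w(T_s)/2^s\le4w(T_s)/2^s$. Summing over the scales gives at most
\[
4\sum_{f\in T}w(f)\sum_{s:\,2^{s+1}>w(f)}2^{-s}\le16n' .
\]

To build all the lists $v_1,\dots,v_p$, write down the pairs of a remaining edge and one of its
endpoints, in preorder of the endpoint, and sort them stably by $s$.
The keys lie in a range of size $K=O(1+\log U)$.
If $K\le m'$, a counting sort with one processor per block of $K$ items takes $O(m')$
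work and $O(K+\log n)$ depth.
If $K>m'$, one processor distributes the items using a hash table, in $O(m')$ expected time.
The groups are then found by prefix sums, and Corollary~\ref{cor:unweighted} is applied
once to the disjoint union of the contracted graphs, in $O(h)$ rounds.
\QED

\end{document}
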